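# Bernstein Theorems for Algebraic Minimal Hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article determines the real algebraic minimal hypersurfaces in $\mathbb R^4$ that have at most isolated singularities. Up to rigid motion there are two, the hyperplane and the Clifford cone. In particular, a complete embedded algebraic minimal hypersurface in $\mathbb R^4$ is flat. Nothing is assumed about degree, topology, or stability.

In higher dimensions, a nonlinear polynomial solution of the minimal surface equation is shown to produce a nonsingular algebraic minimal hypersurface in a sphere that is not isoparametric. There is no such solution on $\mathbb R^8$, the first dimension in which Bernstein's theorem fails.

## 0. Introduction

A minimal hypersurface in $\mathbb R^n$ is *algebraic* if some nonzero polynomial vanishes on it. In $\mathbb R^4=\mathbb C^2$, the simplest examples are the hyperplane and the Clifford cone
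$$|z_1|^2=|z_2|^2 .$$

Bryant's classification of the Levi-flat minimal hypersurfaces [Bry] contains infinitely many more, namely the cones $\operatorname{Im}(z_1^p\bar z_2^{\,q})=0$ over Lawson's ruled surfaces [La]. When $p+q>2$, these cross themselves along a surface. His list also contains the nonsingular hypersurface $\operatorname{Im}(z_2e^{-z_1})=0$ and a periodic example, but these are transcendental. The first result here is that this pattern has nothing to do with Levi-flatness.

**Theorem 1.** *Let $Z^\circ\subset\mathbb R^4$ be a connected, embedded, algebraic minimal hypersurface whose closure $Z$ is obtained by adding at most finitely many points. Then $Z$ is congruent to a hyperplane or to the Clifford cone.*

Thus, every such hypersurface is Levi-flat for some orthogonal complex structure. The cones above show that self-intersections cannot be allowed. The catenoid, and the periodic hypersurface with isolated singularities studied in [Tk], show that algebraicity cannot be dropped.

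The study of algebraic minimal cones goes back to Hsiang [Hs], who classified the quadratic ones. In $\mathbb R^4$, Perdomo [Pe1] excluded cubic cones with an isolated singularity. L. Heller and S. Heller [HH] recently proved that Lawson's embedded surfaces of genus greater than one are not algebraic. For nonzero constant mean curvature in $\mathbb R^3$, a result in the spirit of Theorem 1 is due to Barbosa and do Carmo [BC].

The second result concerns the old question of whether the counterexamples to Bernstein's theorem [BDG] include a polynomial.

**Theorem 2.** *Suppose that the minimal surface equation on $\mathbb R^n$ has a polynomial solution of degree greater than one. Then, for some $m$ with $9\le m\le n$, there is an irreducible homogeneous polynomial $p$ on $\mathbb R^m$ such that*

1. *$\nabla p\neq0$ away from the origin,*
2. *all level sets of $p$ are minimal, and*
3. *the minimal hypersurface $\{p=0\}\cap S^{m-1}$ is not isoparametric.*

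*In particular, every polynomial solution on $\mathbb R^8$ is affine.*

The closest earlier work is Guo's [Gu]. He showed that the leading term of a solution has area-minimizing level sets and factors as $p^kQ$ with $Q\ge0$. He also excluded isoparametric cones and, on $\mathbb R^8$, reduced the problem to the case that $p$ is cubic. The new point is to eliminate the factor $Q$, by showing that complex minimal cones have real points (Theorem 3 in §3.1).

Cui [Cu], following a question of Perdomo, has conjectured that nonsingular algebraic minimal hypersurfaces in spheres are isoparametric. By Theorem 2, that conjecture would exclude nonlinear polynomial solutions in every dimension. I have not been able to exclude them unconditionally when $n\ge9$.

In §1, I determine the possible links of the tangent cones in Theorem 1. In §2, I show that these cones are smooth and then study the ends. The decisive fact is that an algebraic planar end forces a reflection symmetry of the whole hypersurface. Theorem 2 is proved in §3, which is independent of §§1–2. Standard facts about semialgebraic sets [BCR] and about minimal hypersurfaces and minimizing boundaries [Gi], [Sn] are used freely.

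## 1. The Links

**Proposition 1.** *Let $M\subset S^3$ be a closed, connected, embedded minimal surface on which a nonzero homogeneous polynomial vanishes. Then $M$ is a great sphere or a Clifford torus.*

An embedded minimal sphere in $S^3$ is a great sphere [Al], and an embedded minimal torus is a Clifford torus [Bre]. So assume throughout this section that $M$ has genus at least two. I will derive a contradiction.

### 1.1. The flat connections

Identify $S^3$ with $\operatorname{SU}(2)$. Let $f$ be the inclusion of $M$, let $\nu$ be a unit normal, and split $f^{-1}df=\alpha'+\alpha''$ into types. The form $\alpha'$ is nowhere zero. The connections
$$\nabla^\lambda=d+\tfrac12(1-\lambda^{-1})\,\alpha'+\tfrac12(1-\lambda)\,\alpha'',\qquad\lambda\in\mathbb C^*,$$
are flat [Hi], and $\nabla^1=d$. The Hopf differential $Q=\langle\partial f,\partial\nu\rangle$ is holomorphic and not identically zero. Because of the genus, it has a zero.

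I will use the following theorem of S. Heller [He]: *For a closed, oriented, immersed minimal surface of genus at least two in $S^3$, the holonomy of $\nabla^\lambda$ is nonabelian for generic $\lambda$.*

### 1.2. Complexification

The components of $f$ and $\nu$ generate a field of transcendence degree two over $\mathbb C$ that is stable under conjugation. Let $X$ be a smooth projective model of this field, with real structure $\sigma$. The Hodge star of $M$ is rational in $f$ and $\nu$, so $\alpha'$, $\alpha''$, and $Q$ are rational tensors on $X$.

The maps $f$ and $\nu$ extend holomorphically to a tubular neighborhood $\Omega$ of the diagonal $M\subset M\times\bar M$. Local coordinates on $\Omega$ will be written $(z,w)$, with $w=\bar z$ on $M$. There is a meromorphic map $j:\Omega\dashrightarrow X$ that is generically a local biholomorphism.

Let $\mathcal F$ be the foliation of $X$ defined by $\alpha'=0$. It pulls back to $dz=0$, and its conjugate $\sigma\mathcal F$ is defined by $\alpha''=0$. The formula for $\nabla^\lambda$ shows:

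$(*)$ *Parallel transport along a leaf of $\mathcal F$ is entire in $\lambda$. Along a leaf of $\sigma\mathcal F$, it is entire in $\lambda^{-1}$.*

This is the observation underlying the method of [DPW]. The argument now divides according to whether $\mathcal F$ has a rational first integral.

### 1.3. First case

Suppose that it does. After blowing up, the first integral gives a morphism $h:X\to B$ onto a curve, with connected fibers.

Let $U\subset X$ be a $\sigma$-invariant Zariski open set on which $\alpha'$ and $\alpha''$ are regular. Over some Zariski open $B_1\subset B$, the map $h:U_1=U\cap h^{-1}(B_1)\to B_1$ is a fiber bundle with connected fibers. Choose a base point in $U_1\cap j(M)$, and let $\rho_\lambda$ be the holonomy representation of $\pi_1(U)$.

Let $N\subset\pi_1(U)$ be the image of the fundamental group of the fiber through the base point, and set $N'=\sigma N$. Since $\pi_1(U_1)\to\pi_1(U)$ is onto, both subgroups are normal. The conjugate fiber maps nonconstantly to $B$, and a nonconstant map of algebraic curves has image of finite index on fundamental groups. Hence $NN'$ has finite index in $\pi_1(U)$.

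If $\gamma\in N\cap N'$, then $(*)$ shows that $\rho_\lambda(\gamma)$ is constant in $\lambda$, so it equals $\rho_1(\gamma)=I$. Since $[N,N']\subset N\cap N'$, the groups $\rho_\lambda(N)$ and $\rho_\lambda(N')$ commute.

When $|\lambda|=1$, reality gives $\rho_\lambda(\sigma\gamma)=(\rho_\lambda(\gamma)^*)^{-1}$. Thus every element of $\rho_\lambda(N)$ commutes with the adjoint of every element of $\rho_\lambda(N)$. In particular, these matrices are normal. A normal matrix and its adjoint are polynomials in each other, so $\rho_\lambda(NN')$ is abelian. By analyticity, this holds for all $\lambda$.

Off an analytic hypersurface in $\Omega$, the map $j$ is holomorphic with values in $U$. The fundamental group of this complement maps onto $\pi_1(\Omega)=\pi_1(M)$. Consequently, on some finite unramified cover of $M$, every $\nabla^\lambda$ has abelian holonomy. This contradicts Heller's theorem.

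### 1.4. Second case

Suppose that $\mathcal F$ has no rational first integral. Replace $X$ by a model on which $\omega=\sqrt Q$ is a rational $1$-form. This form is closed and defines $\mathcal F$. There is still no rational first integral, since the symmetric functions of one would descend.

By Jouanolou's theorem [Jo], $\mathcal F$ has only finitely many invariant algebraic curves. By Seidenberg's theorem [Bru, Chapter 1], I can assume that its singularities are reduced. Then at most two separatrices pass through each singular point, and they are smooth and transverse.

Let $U$ now be the Zariski open set on which $\alpha'$, $\alpha''$, and $\omega$ are regular and $\omega\ne0$. The components of the polar divisor of $\omega$ are invariant. Call the other invariant algebraic curves *finite*.

#### 1.4.1. Finite curves miss the poles

Suppose that a finite curve meets a polar curve. Near the intersection they are the axes $s_2=0$ and $s_1=0$, and
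$$\omega=c\,ds_1/s_1+d\varphi,$$
where $\varphi$ has poles only along $s_1=0$. Since $\omega$ restricts to zero on $s_2=0$, it follows that $c=0$ and that $\varphi$ is constant on that axis. Then $\varphi$ is indeterminate at the origin, which gives infinitely many separatrices. This is impossible.

#### 1.4.2. Reaching a transcendental leaf

Let $Q$ vanish to order $k\ge1$ at a point of $M$. Choose the coordinate $z$ centered there so that, after substituting $z=t^2$,
$$j^*\omega=d(t^{k+2}).$$
Regard $j$ as a meromorphic map in the variables $(t,w)$.

The curve $w\mapsto j(0,w)$ is nonconstant, because $f$ is an immersion. It does not lie in the polar divisor, because $j^*\omega$ has no pole. Choose a small generic $w_0$. Then $j$ is holomorphic at $(0,w_0)$, the point $a=j(0,w_0)$ is not a pole, and $j(t,w_0)\in U$ for small $t\neq0$.

Consider the union of $\{a\}$ with all the finite curves, and let $E$ be its connected component containing $a$. By §1.4.1, $\omega$ is holomorphic near $E$. Since it restricts to zero on $E$, it has a single-valued primitive $x$ near $E$ that vanishes on $E$. Note that $x\circ j=t^{k+2}$.

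If $x^{-1}(0)$ coincided with $E$ near $E$, the nearby level sets of $x$ would be compact, giving infinitely many invariant algebraic curves. So $x^{-1}(0)$ has another local branch that meets $E$. This branch lies in no algebraic curve, since such a curve would be finite and would belong to $E$. Hence the branch contains a point $a'\in U$. Let $\tau$ be a small disk through $a'$, transverse to $\mathcal F$ and parametrized by $x$.

I claim that, for some arbitrarily small $t\neq0$, the points $j(t,w_0)$ and $\tau(t^{k+2})$ are joined by a path in a level set of $x$. This is a local form of the connectedness phenomenon studied by Simpson [Sp].

To see it, blow up until $x^{-1}(0)$ has normal crossings. Each of its points then has a bidisk neighborhood on which $x=y^e$, where $y$ is a monomial whose nonzero level sets are connected. The map $y$ is open. So if a sequence with $x\neq0$ converges to one point of $y^{-1}(0)$, its terms can be moved within their level sets to converge to any other point of $y^{-1}(0)$. Cover a path in $x^{-1}(0)$ from $a$ to $a'$ by finitely many such bidisks, and apply this repeatedly to a sequence $j(t_i,w_0)$ with $t_i\to0$. This proves the claim.

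For small nonzero values of $x$, the level sets are smooth and meet $X\setminus U$ discretely. So the path can be taken in $U$.

#### 1.4.3. Comparing the two disks

The path just found deforms, within leaves, as $t$ varies in a small open set. Let $g(t,\lambda)\in\operatorname{SL}(2,\mathbb C)$ be parallel transport along it. By $(*)$, $g$ is entire in $\lambda$.

By flatness, $g$ is a gauge transformation between the pullbacks of $\nabla^\lambda$ under
$$t\mapsto(t^2,w_0)\in\Omega\qquad\text{and}\qquad t\mapsto\tau(t^{k+2})\in U .$$
Both pullbacks are holomorphic on a full disk $|t|<\epsilon$ when $\lambda\neq0$. Since $g$ solves a linear differential equation in $t$, it extends holomorphically to $\{|t|<\epsilon\}\times\mathbb C^*$. Its negative Laurent coefficients in $\lambda$ vanish on an open set, and so vanish identically. Thus $g$ is holomorphic and invertible at $\lambda=0$ on the whole disk.

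Comparing coefficients of $\lambda^{-1}$ now shows that $g(t,0)$ conjugates the two pullbacks of $\alpha'$. Write $\alpha'=A(z,w)\,dz$ on $\Omega$. The first pullback is $2t\,A(t^2,w_0)\,dt$, while the second is divisible by $t^{k+1}$. Hence $A(0,w_0)=0$. This is false for small $w_0$, since $A(0,0)\neq0$.

This completes the proof of Proposition 1. ∎

## 2. Hypersurfaces in $\mathbb R^4$

Let $Z$ be as in Theorem 1. Since $Z^\circ$ is connected and real analytic, the polynomials vanishing on it are the multiples of one irreducible polynomial $F$. Up to a set of lower dimension, $Z$ is a union of components of $\{F=0,\ \nabla F\neq0\}$. In particular, $Z$ is semialgebraic.

By Crofton's formula, $Z$ has volume at most $Cr^3$ in every ball of radius $r$. Hence $Z$ is stationary across its singular points, the monotonicity formula applies, and $Z$ is unbounded.

### 2.1. A curvature estimate

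Let $A$ now denote the second fundamental form.

**Lemma 1.** *For any choice of origin, $|x|\,|A(x)|$ is bounded on $Z^\circ$ as $|x|\to\infty$ and as $|x|\to0$.*

*Proof.* The two limits are treated together. Let $\kappa(t)$ be the maximum of $|A|$ on $Z\cap\{|x|=t\}$, and choose a semialgebraic curve $x(t)$ along which it is attained. Both have Puiseux expansions. In particular, $x'(t)$ tends to a unit vector $v$.

If the lemma fails, then $t\kappa(t)\to\infty$. Set
$$Z_t=\kappa(t)\bigl(Z-x(t)\bigr),\qquad F_t(y)=F\bigl(x(t)+y/\kappa(t)\bigr).$$
The coefficients of $F_t$ are semialgebraic in $t$. So, up to scale, $F_t$ converges to a nonzero polynomial $F_\infty$.

Fix $s\in\mathbb R$ and put $t'=t+s/\kappa(t)$. Then $t'/t\to1$, so
$$\kappa(t')/\kappa(t)\to1,\qquad \kappa(t)\bigl(x(t')-x(t)\bigr)\to sv .$$
Comparing the limits of $F_t$ and $F_{t'}$ shows that $F_\infty(y+sv)$ is a multiple of $F_\infty(y)$. The two have the same leading part, so they are equal.

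On compact sets, $Z_t$ satisfies $|A|\le1+o(1)$, and $|A|=1$ at the origin. A subsequence therefore converges smoothly, with finite multiplicity, to a nonflat complete minimal hypersurface. The limit is properly embedded by the maximum principle, and it lies in $\{F_\infty=0\}$. Hence it is tangent to $v$ and has the form $\Sigma\times\mathbb R$.

Take a nonflat component of $\Sigma\subset\mathbb R^3$. It is algebraic, so its Gauss map has bounded degree and its total curvature is finite. Being embedded, it has parallel ends, which are graphs of functions $\beta\log r+O(1)$ [Sc]. Along a ray, such a function has a Puiseux expansion, so $\beta=0$. The height is then a bounded harmonic function on a finitely punctured compact Riemann surface. It is therefore constant, which is a contradiction. ∎

### 2.2. Tangent cones

By Lemma 1 and monotonicity, the rescalings of $Z$ at infinity, or at a point of $Z$, subconverge smoothly away from the origin to a cone, with finite multiplicity. The link of this cone is a closed embedded minimal surface in $S^3$, and it is connected by Frankel's theorem [Fr].

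The highest homogeneous part of $F$ (at infinity) or the lowest (at a point) vanishes on the cone. By Proposition 1, the cone is a hyperplane or a Clifford cone. Only finitely many of these lie in the zero set of a given polynomial, and the set of limits is connected. So the tangent cone is unique.

The link is two-sided, and $Z^\circ$ is embedded. Hence, near infinity or near the point, $Z^\circ$ is a finite union of disjoint normal graphs over the cone.

### 2.3. Clifford ends

**Lemma 2.** *There do not exist two disjoint minimal graphs over the exterior of a ball in the Clifford cone whose blow-downs converge smoothly to that cone.*

*Proof.* By the Harnack inequality, their rescaled and normalized differences would subconverge to a positive Jacobi field on the punctured cone. Its average over the link would be a positive solution of
$$r^2u''+2ru'+2u=0\qquad(0<r<\infty).$$
Every solution is a multiple of $r^{-1/2}\cos(\frac{\sqrt7}2\log r+c)$, so none is positive. ∎

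Suppose that the tangent cone of $Z$ at infinity is a Clifford cone. By Lemma 2 it has multiplicity one, so the density of $Z$ at infinity is $\pi/2$.

Assume first that $Z$ has a singular point. The density there is at most $\pi/2<2$, and it is not $1$, by Allard's theorem. By §2.2, the tangent cone at that point is a Clifford cone of multiplicity one. Equality then holds in the monotonicity formula, so $Z$ is this cone.

Assume instead that $Z$ is nonsingular. Mazet [Ma] proved that *a properly embedded minimal hypersurface in $\mathbb R^4$ whose tangent cone at infinity is the Clifford cone with multiplicity one is, after a translation, invariant under $\operatorname O(2)\times\operatorname O(2)$.* The end of $Z$ is therefore the graph of a function $u(r)$ over the cone.

This function is semialgebraic, so for large $r$ it either has a fixed sign or vanishes identically. The first alternative contradicts Lemma 2, applied to $Z$ and the cone itself. In the second, analytic continuation shows that $Z$ is the cone, which is singular. So the nonsingular case does not occur.

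### 2.4. Planar ends

It remains to treat the case in which the tangent cone at infinity is the hyperplane $x_4=0$, with any multiplicity. Each end is then a graph $x_4=u(x)$, where $x\in\mathbb R^3$ and $r=|x|$ is large. The function $u$ satisfies
$$\Delta u=N(u),\qquad N(u)=\nabla^2u(\nabla u,\nabla u)-|\nabla u|^2\Delta u .$$
Since $u=o(r)$ and $u$ is semialgebraic, $u=O(r^{1-\delta})$ for some $\delta>0$. All such estimates below include the corresponding scaled estimates for derivatives, which follow from Schauder theory.

#### 2.4.1. The expansion

Write $h_\ell$ for a harmonic homogeneous polynomial of degree $\ell$ on $\mathbb R^3$. For $k\geq1$, let $V_k$ be the span of the functions
$$h_\ell(x)\,r^{-\ell-k},\qquad 0\le \ell\le k-1,\quad \ell+k\ \text{odd}.$$
Each element of $V_k$ is homogeneous of degree $-k$ and is $r$ times a rational function of $x$.

**Lemma 3.** *There is an asymptotic expansion $u\sim a+\sum_{k\ge1}u_k$ with $a\in\mathbb R$ and $u_k\in V_k$.*

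*Proof.* Recall the following consequence of expansion in spherical harmonics. If $w=O(r^s)$ and $\Delta w=O(r^{s'-2})$ near infinity, where $s'<s$ and $s'\notin\mathbb Z$, then $w$ is a finite sum of homogeneous harmonic functions with degrees in $(s',s]$, plus $O(r^{s'})$.

If $u=O(r^{1-\delta})$, then $N(u)=O(r^{-1-3\delta})$. Finitely many applications of the fact just recalled therefore give $u=a+O(r^{-1/2})$.

Suppose inductively that
$$w=u-a-\sum_{k<K}u_k=O(r^{-K+1/2}),$$
and that $\sum_{k<K}u_k$ solves the equation up to homogeneous terms of degree $-K-2$ and lower. Then
$$\Delta w=f_K+O(r^{-K-5/2}),$$
where $f_K$ is the part of $N(\sum_{k<K}u_k)$ of degree $-K-2$.

The function $f_K$ is a sum of rotation-equivariant trilinear expressions in $u_{k_1},u_{k_2},u_{k_3}$ with $k_1+k_2+k_3=K-2$. Thus it is a polynomial times an odd power of $r$, and its spherical harmonics have degree at most $\sum(k_i-1)=K-5$. Since
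$$\Delta\bigl(h_\ell\,r^{-\ell-K}\bigr)=\bigl(K(K-1)-\ell(\ell+1)\bigr)\,h_\ell\,r^{-\ell-K-2},$$
there is a $v\in V_K$ with $\Delta v=f_K$.

It follows that $w-v$ is a homogeneous harmonic function of degree $-K$, plus $O(r^{-K-1/2})$. That harmonic function has the form $h_{K-1}r^{1-2K}$, which also lies in $V_K$. This completes the induction. ∎

#### 2.4.2. The reflection

Split
$$F(x,a+t)=F_0(x,t)+F_1(x,t)$$
into its even and odd parts in $t$, and substitute the expansion of $u-a$ for $t$. Every homogeneous term arising from $F_0$ is a rational function of $x$. Every term arising from $F_1$ is $r$ times a rational function.

The sum of the two series is zero, and $r$ is not a rational function of $x$. So each series is zero. Thus $F_0(x,u-a)$ and $F_1(x,u-a)$ decay faster than every power of $r$. They are semialgebraic and real analytic, so they vanish identically.

Consequently, $F(x,a+t)$ divides both $F_0$ and $F_1$, and so it is even or odd in $t$. That is, *$F$ is invariant up to sign under reflection in the hyperplane $x_4=a$.*

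If two ends had different heights $a$, the product of the two reflections would be a nontrivial vertical translation preserving $F$ up to sign. Then $F$ would be independent of $x_4$. This is impossible, because $F$ vanishes on a graph.

So all ends have the same height $a$, and $x_4-a$ tends to zero at infinity on $Z$. For $\epsilon>0$, the vector field $(x_4-a-\epsilon)_+\,\partial_4$ has compact support on $Z$. Stationarity shows that $x_4$ is locally constant on $Z^\circ\cap\{x_4>a+\epsilon\}$. If this set were nonempty, analyticity would make $x_4$ a constant greater than $a$ on $Z$, which is absurd. Hence $x_4\le a$ on $Z$, and similarly $x_4\ge a$. Thus $Z$ is a hyperplane.

This completes the proof of Theorem 1. ∎

## 3. Polynomial Graphs

For a real or holomorphic function $u$, set
$$\mathcal L(u)=(\nabla u\cdot\nabla u)\,\Delta u-\nabla^2u(\nabla u,\nabla u),$$
where the dot product is extended complex bilinearly. Write $R=z\cdot z$.

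A regular real level set of $u$ is minimal exactly when $\mathcal L(u)$ vanishes on it. Direct calculation gives
$$\mathcal L(\phi\circ u)=\phi'(u)^3\mathcal L(u),\qquad \mathcal L(eu)\equiv e^3\mathcal L(u)\pmod u. \tag{1}$$

### 3.1. Real points of complex minimal cones

Brelot and Choquet [BCh] showed that a nonconstant nonnegative polynomial cannot divide a nonzero harmonic polynomial. The next result can be regarded as a nonlinear relative of theirs.

**Theorem 3.** *Let $q$ be an irreducible homogeneous polynomial on $\mathbb C^m$, with $m\ge3$, that divides $\mathcal L(q)$. Then either $q$ vanishes at some nonzero real point or $q$ is a constant multiple of $R$.*

*Proof.* Each point of $\mathbb{CP}^{m-1}$ can be written as $[x+iy]$ with $x\perp y$ and $|y|\le|x|$. The function $\tau=|y|/|x|$ is determined by
$$\frac{|R(z)|}{\|z\|^2}=\frac{1-\tau^2}{1+\tau^2}.$$
It equals $0$ exactly at the real points and $1$ exactly on the quadric $R=0$, and it is smooth elsewhere.

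Suppose that both alternatives fail. Then the minimum $\tau_0$ of $\tau$ on the hypersurface $V=\{q=0\}$ lies in $(0,1)$. After a real rotation, it is attained at $[1,i\tau_0,0]$. Use affine coordinates $[1,\,i\tau_0+g,\,w]$, with $g\in\mathbb C$ and $w\in\mathbb C^{m-2}$.

The function $\tau$ is even in $w$. When $w=0$, it is even in $\operatorname{Re}g$, and it equals $\tau_0+\operatorname{Im}g$ for small imaginary $g$. When $g=0$ and $w$ is real, it equals $\tau_0(1+|w|^2)^{-1/2}$. So the inequality $\tau\ge\tau_0$ gives
$$\operatorname{Im}g\ \ge\ \beta(w)-C\bigl(|g|^2+|w|^4\bigr)\qquad\text{on }V\text{ near }(g,w)=0. \tag{2}$$
Here $\beta$ is a real quadratic form, with $\beta(w)=\frac12\tau_0|w|^2$ for real $w$.

The line $w=0$ contains real points, so it does not lie in $V$. By Weierstrass preparation, $V$ is locally given by the roots $g_1(w),\dots,g_k(w)$ of a monic polynomial whose discriminant is not identically zero.

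On a complex line $w=sw_0$, each nonzero branch has a Puiseux expansion $cs^\gamma+\cdots$. If $\gamma<2$, then (2) fails for a suitable argument of $s$. So $\gamma\geq2$ on every line. The $l$-th elementary symmetric function of the roots therefore vanishes to order at least $2l$, and hence $g_i=O(|w|^2)$.

The sum of the roots is holomorphic, so
$$\textstyle\sum_i g_i=G(w)+O(|w|^3)$$
for a complex quadratic form $G$. By (2), $\operatorname{Im}G$ is positive definite on real vectors. In particular, $\Delta G\neq0$.

On the other hand, choose a small closed ball $B\subset\mathbb C^{m-2}$ on which the initial form of the discriminant does not vanish. For small $\epsilon$, the roots are holomorphic on $\epsilon B$. At its center, the Cauchy estimates give $\nabla g_i=O(\epsilon)$ and $\nabla^2g_i=O(1)$.

Put $h=i\tau_0+g_i$ and $b=h-w\cdot\nabla h$. The condition $\mathcal L(q)=0$ on the cone $z_2=z_1h(w/z_1)$ reads $\operatorname{tr}(\mathcal A\,\nabla^2h)=0$, where
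$$\mathcal A=(1+b^2+\nabla h\cdot\nabla h)(I+w\otimes w)-(\nabla h-bw)\otimes(\nabla h-bw).$$
At the center of $\epsilon B$, this is $\mathcal A=(1-\tau_0^2)I+O(\epsilon^2)$. Thus $\Delta g_i\to0$ there as $\epsilon\to0$. Summing over $i$ gives $\Delta G=0$, a contradiction. ∎

### 3.2. Reduction to a regular cone

The arguments of this subsection overlap with those of [Gu] and are included for completeness. Call a nonconstant homogeneous real polynomial $H$ *minimizing* if every set $\{H>c\}$ locally minimizes perimeter.

A minimizing $H$ changes sign near each of its zeros. For instance, if $H\geq0$ near a zero, the minimizing sets $\{H\le\epsilon\}$ would contain that zero while their volume near it tended to $0$. This violates the density estimate. So $C_H=\{H=0\}$ is the boundary of $\{H>0\}$.

Let $P$ be a polynomial solution of degree $e\ge2$, with leading part $H$. Its subgraph minimizes perimeter. Rescale the subgraph by $1/\rho$ about the point $(0,c\rho^e)$ and let $\rho\to\infty$. The limit is $\{H>c\}\times\mathbb R$, so $H$ is minimizing. The cone $C_H$ is not a hyperplane, since otherwise monotonicity would make the graph flat.

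Suppose that $C_H$ is singular at some $x_0\neq0$, and let $H'$ be the lowest Taylor term of $H$ at $x_0$. Its superlevel sets are limits of rescaled superlevel sets of $H$, so $H'$ is minimizing. By homogeneity of $H$, it is constant in the direction $x_0$. Its zero set is the tangent cone at $x_0$, which is not a hyperplane, by De Giorgi's regularity theorem. So $H$ can be replaced by the restriction of $H'$ to $x_0^\perp$.

Repeating this step gives a minimizing polynomial $H$ on some $\mathbb R^m$, with $m\le n$, whose cone $C=C_H$ is nonflat and smooth away from the origin. By Simons's theorem [Si], $m\ge8$. The link $\Sigma$ of $C$ is connected [Fr]. So the ideal of $C$ is generated by one irreducible homogeneous polynomial $p$, of degree $d$ say. Write $H=p^kQ$ with $p\nmid Q$.

For $x\in\Sigma$, let $k(x)$ be the order of vanishing of $H$ along the normal line to $C$ at $x$. For small $c>0$, the level set $H=c$ is, near $\Sigma$, the graph of a positive function $u_c$ over $C$. As $c\to0$, the value $u_c(x)$ is comparable to $c^{1/k(x)}$.

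By the Harnack inequality, the values of $u_c$ at any two points of $\Sigma$ are comparable, uniformly in $c$. So $k(x)$ is constant, and it equals its generic value $k$. This forces $\nabla p\neq0$ and $Q\ne0$ along $\Sigma$.

Off $C$, neither $p$ nor $Q$ vanishes. Together with Euler's identity, this shows that *neither $\nabla p$ nor $Q$ has a nonzero real zero.*

### 3.3. Removing the factor $Q$

The level sets of $H$ are minimal, so $\mathcal L(H)=0$. Let $q$ be an irreducible complex factor of $Q$. Near a generic point of $q=0$, the polynomial $H$ is a power of the product of $q$ and a unit. By (1), $q$ divides $\mathcal L(q)$. Theorem 3 then shows that $q$ is a multiple of $R$.

Consequently, $H$ is a constant times $p^kR^a$ for some $a\geq0$. Put $b=a/k$ and $u=\log p+b\log R$, so that $\mathcal L(u)=0$. Near a point where $R=0$ and $p\ne0$,
$$\nabla u\cdot\nabla u=\frac{4b(d+b)}R+O(1),\qquad \Delta u=\frac{2b(m-2)}R+O(1),\qquad\nabla u\cdot\nabla R=2(d+2b).$$
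Since $\nabla^2u(\nabla u,\nabla u)=\frac12\nabla u\cdot\nabla(\nabla u\cdot\nabla u)$, it follows that
$$\mathcal L(u)=\frac{4b\,(d+b)\bigl(d+2b(m-1)\bigr)}{R^2}+O(R^{-1}).$$
As $b\geq0$, this forces $b=0$. Thus $Q$ is constant, and all level sets of $p$ are minimal.

### 3.4. The first eigenvalue

The level sets of $p$ give a deformation of $C$ through minimal hypersurfaces. Hence $1/|\nabla p|$ is a positive Jacobi field on $C$, homogeneous of degree $1-d$. Its restriction $\phi$ to $\Sigma$ satisfies
$$\Delta_\Sigma\phi+|A|^2\phi=(d-1)(m-2-d)\,\phi .$$
Since $\phi>0$, the largest eigenvalue of $\Delta_\Sigma+|A|^2$ is
$$\mu=(d-1)(m-2-d).$$

Suppose that $\Sigma$ were isoparametric, with $g\ge2$ distinct principal curvatures. Then $|A|^2=(g-1)(m-2)$, and $\Sigma$ lies in the zero set of a homogeneous polynomial of degree $g$ [CR, Chapter 3]. So $d\le g$, and
$$\mu=(g-1)(m-2)>(d-1)(m-2-d),$$
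which is absurd. Thus $\Sigma$ is not isoparametric.

Finally, every closed minimal hypersurface in $S^{m-1}$ that is not totally geodesic satisfies $\mu\ge m-2$ [Si]. Equality holds only for products of two spheres [Pe2], and these are isoparametric. Hence
$$(d-1)(m-2-d)>m-2 .$$
When $m=8$, the left side is at most $6$ for every integer $d$. Therefore $m\ge9$.

This completes the proof of Theorem 2. ∎

**Remark.** Two questions are left open. The first is whether a polynomial $p$ with the properties in Theorem 2 exists at all. The second is whether the cones over Lawson's ruled surfaces are the only irreducible algebraic minimal cones in $\mathbb R^4$ that have self-intersections.
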